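\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ms}{\operatorname{SS}}

\title[Bilipschitz triviality and Whitney equisingularity]{Bilipschitz triviality implies Whitney equisingularity for isolated complete intersection singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bilipschitz trivial families of isolated complete intersection singularities of arbitrary dimension. We prove that such families are Whitney equisingular, and in particular equimultiple. For hypersurfaces we obtain the same conclusion from an ambient trivialization which is only quasiconformal.
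\end{abstract}

\maketitle

\section{Introduction}

Let $(X,0)\subset(\C^N,0)$ be an isolated complete intersection singularity (ICIS) of dimension $n\ge1$. Denote by $\mu^{(k)}(X)$ the Milnor number of the $k$-dimensional section of $X$ by a generic linear subspace. The sequence
\[
\mu^*(X)=(\mu^{(n)}(X),\ldots,\mu^{(0)}(X))
\]
begins with the Milnor number $\mu(X)$ and ends with the multiplicity minus one. A \emph{family of ICIS} is given by a holomorphic germ $F:(\C^N\times\C,0)\to(\C^{N-n},0)$ such that $F(0,t)=0$ and $F(\cdot,0)$ defines an ICIS. We write $\mathcal X=F^{-1}(0)$ and $X_t=\{z:F(z,t)=0\}$. The family is \emph{Whitney equisingular} if $\mathcal X$ is smooth off the $t$-axis and satisfies Whitney's conditions along it. This happens exactly when $\mu^*(X_t)$ is constant, by Teissier \cite{T} and Brian\c con--Speder \cite{BS2} for hypersurfaces and by Gaffney \cite{G1,G2} in general.

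Whitney equisingular families are topologically trivial, and the example of Brian\c con and Speder \cite{BS1} shows that the converse is false. Let us call the family \emph{bilipschitz trivial} if there are a germ of homeomorphism
\[
(X_0\times\C,0)\to(\mathcal X,0),\qquad (z,t)\mapsto(h_t(z),t),\qquad h_t(0)=0,
\]
and a constant $L\ge1$ such that
\[
L^{-1}|z_1-z_2|\le|h_t(z_1)-h_t(z_2)|\le L|z_1-z_2|.
\]
The maps $h_t$ need not extend to $\C^N$, be subanalytic, or be Lipschitz in $t$. Is a bilipschitz trivial family Whitney equisingular?

If the trivialization is the flow of a Lipschitz vector field, then Verdier's condition \cite{V1} holds and the answer is yes. A bilipschitz trivialization need not be of this kind (see \cite{PP}). The answer is also positive for curves, whose multiplicity is a bilipschitz invariant. For normal surfaces, Neumann and Pichon \cite{NP} derive Zariski equisingularity from the constancy of the Lipschitz type. Particular families with non-constant $\mu^*$ are shown not to be bilipschitz trivial in \cite{K,BFN,BF}.

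To our knowledge the question has remained open for $n\ge3$, even for hypersurfaces. In these dimensions the multiplicity of an analytic set is not a bilipschitz invariant \cite{BFSV}, although it is preserved when $L$ is close enough to $1$ \cite{C}. For hypersurfaces, the multiplicity is an ambient bilipschitz invariant when $N\le4$ \cite{S2}, and it is constant in $\mu$-constant families \cite{FP}. These results concern only the last term of $\mu^*$.

Our first result answers the question in every dimension and codimension.

\begin{thm}\label{main}
In a bilipschitz trivial family of ICIS the sequence $\mu^*(X_t)$ is constant for small $t$. Hence the family is Whitney equisingular and equimultiple.
\end{thm}

In particular, a deformation of a function with an isolated critical point is $\mu^*$-constant if it is bilipschitz trivial for right, right-left or contact equivalence, since each of these trivializes the zero sets.

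For ambient trivializations the metric hypothesis can be weakened. We call the family \emph{quasiconformally trivial} if some germ of homeomorphism $(z,t)\mapsto(h_t(z),t)$ of $(\C^N\times\C,0)$, with $h_t(0)=0$, takes $X_0\times\C$ onto $\mathcal X$, and the maps $h_t$ are quasiconformal on a fixed ball with a common bound for their dilatations.

\begin{thm}\label{second}
A quasiconformally trivial family of isolated hypersurface singularities is Whitney equisingular. The same holds for a quasiconformally trivial family of ICIS with constant Milnor number.
\end{thm}

Thus the Brian\c con--Speder family has no quasiconformal trivialization.

\begin{rem}
Both proofs use that the constants and the neighborhoods do not depend on $t$. We make no claim about families whose members are only assumed to be equivalent as individual germs, nor about non-isolated singularities.
\end{rem}

\section{Itinerary and notation}\label{itinerary}

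We rely on the following criterion \cite{T,G1,G2}.

\begin{thm}\label{criterion}
A family of ICIS with $\mu^*(X_t)$ constant is Whitney equisingular.
\end{thm}

Our plan shares its focus on Hopf fibers with Rosas' proof that the algebraic multiplicity of a foliation in $(\C^2,0)$ is a bilipschitz invariant \cite{R}. A bilipschitz equivalence does not preserve the Hopf fibers, that is, the complex lines through the origin. However, it distorts ratios of distances by a bounded amount at all scales. Rosas uses this to \emph{redress} the equivalence along the Hopf fibers, and then applies a criterion for equivalences which respect them. He does so by sliding points along leaves. Here we redress sheaves: the same control of ratios will make the rotation along Hopf fibers act on every rescaled limit of the family.

We refer to \cite{KS} for constructible sheaves and for the microsupport $\ms$, which we regard as a set of complex covectors. Coefficients are in $\C$ unless another field is mentioned. By a \emph{family of complexes} we mean a bounded constructible complex $\G$ on a neighborhood of $\C^N\times\{0\}$ in $\C^N\times\C$, with coordinates $(u,s)$. Its slices are denoted by $\G_s$. The family is \emph{perverse} if $\G[1]$ is perverse on $\{s\ne0\}$. Let $\psi\G$ be the complex of nearby cycles for the function $s$, and let $\theta$ be its monodromy automorphism. The stalk of $\psi\G$ at $u$ is $R\Gamma(U,\G_s)$, where $U$ is a small ball centered at $u$ and $s\ne0$ is much smaller. We use three standard facts.

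\begin{enumerate}
\item[(N1)] The functor $\psi$ commutes with proper direct images. In particular, let $A'\subset A$ be compact subanalytic sets such that the groups $H^*(A,A';\G_s)$ form a local system on a punctured disc. Then $H^*(A,A';\psi\G)$ is the fiber of this system, and $\theta$ acts on it as the monodromy.
\item[(N2)] The functor $\psi$ takes perverse families to perverse sheaves, and it is exact on them.
\item[(N3)] Let $\G$ be perverse and let $s_j\to0$, $s_j\neq0$. If $(u_j,\xi_j)\in\ms(\G_{s_j})$ converges to $(u,\xi)$, then $(u,\xi)\in\ms(\psi\G)$.
\end{enumerate}
The last fact holds because the characteristic cycle of $\psi\G$ is the limit of those of the $\G_s$ (see \cite{Gi,BMM}), and the characteristic cycle of a perverse sheaf is effective, with support equal to the microsupport.

Let $P$ be an algebraically constructible perverse sheaf on $\C^N$. Let $\mathcal P$ be its inverse image by $(u,s)\mapsto u/s$, extended by zero to $s=0$, and put
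\[
P^\infty=\psi\mathcal P .
\]
This perverse sheaf is algebraically constructible and is locally constant along the punctured Hopf fibers \cite{V2}. When $s$ turns around $0$, the point $u/s$ turns in its Hopf fiber, so we call $\theta\in\End(P^\infty)$ the \emph{Hopf monodromy}. We say that $P$ is \emph{redressable} if
\[
\theta=\alpha^\infty\quad\text{for some }\alpha\in\End(P).
\]

Consider now a family of ICIS. For positive integers $a,b$, let $\G^{a,b}$ be the constant sheaf on $\{(u,s):F(s^bu,s^a)=0\}$, shifted by $[n]$. It is a perverse family, because this set is a complete intersection where $s\neq0$. The slice $\G^{a,b}_s$ is supported on $s^{-b}X_{s^a}$. We call the perverse sheaves $\psi\G^{a,b}$ the \emph{limits} of the family of ICIS. They are algebraically constructible, since $(u,s)$ is a chart of the blow up of the ideal $(z,s^b)$, and the nearby cycles extend constructibly to its exceptional divisor $\mathbb P^N$. The family of ICIS is \emph{redressable} if all its limits are.

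Given a homeomorphism $\eta$ of $[0,\infty)$, an embedding $h$ is \emph{$\eta$-quasisymmetric} if
\[
\frac{|h(z_1)-h(z_0)|}{|h(z_2)-h(z_0)|}\le\eta\left(\frac{|z_1-z_0|}{|z_2-z_0|}\right)
\]
for all distinct $z_0,z_1,z_2$. We write $B_r$ for the ball of radius $r$ centered at the origin. The first step, proved in Section \ref{first}, is the following.

\begin{prop}\label{redress}
Regard $\C^N$ as a linear subspace of some $\C^{N'}$. Suppose that there are $\varepsilon,\varepsilon'>0$, a function $\eta$, nonzero numbers $t_j\to0$ and $\eta$-quasisymmetric embeddings $h_j:B_\varepsilon\subset\C^{N'}\to\C^{N'}$ such that
\[
h_j(0)=0,\qquad h_j(B_\varepsilon)\supset B_{\varepsilon'},\qquad h_j^{-1}(X_{t_j})=X_0\cap B_\varepsilon .
\]
Then the family is redressable.
\end{prop}

For each limit $P$ fix an algebraic Whitney stratification of $\C^N$ adapted to $P$ and $P^\infty$. A linear form $\ell$, with kernel $H$, is called \emph{generic} if $X_0\cap H$ is an ICIS of dimension $n-1$ and $H\setminus\{0\}$ is transverse to all these stratifications. By Bertini's theorem this excludes only countably many proper algebraic subsets of the dual space. For generic $\ell$ we have
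\begin{equation}\label{generic}
(u,d\ell)\notin\ms(P)\cup\ms(P^\infty)\quad\text{for all }u\in H\setminus\{0\}.
\end{equation}

\begin{prop}\label{nocritical}
Consider a redressable family with $\mu(X_t)=\mu(X_0)\ge1$ for small $t$, and let $\ell$ be generic. Then, in a neighborhood of $0\in\C^N\times\C$, the function $\ell$ has no critical point on $X_t\setminus\{0\}$. Moreover $\mu(X_t\cap H)=\mu(X_0\cap H)$ for small $t$.
\end{prop}

This is the main step, and it occupies Sections \ref{hopf} and \ref{proofnocritical}. If critical points escaped from the origin, the endomorphism $\alpha$ would split the vanishing cycles of $X_0\cap H$ into two orthogonal groups. This is ruled out by the connectedness of the Dynkin diagram. The next proposition, proved in Section \ref{sections}, allows us to repeat the argument.

\begin{prop}\label{heredity}
In the situation of Proposition \ref{nocritical}, if $n\ge2$, then the family $X_t\cap H$ in $H$ is redressable.
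\end{prop}

Theorem \ref{main} is deduced in Section \ref{mainproof} and Theorem \ref{second} in Section \ref{qc}. Two auxiliary lemmas are proved in Section \ref{lemmas}.

\section{Proof of Proposition \ref{redress}}\label{first}

We take limits of rescaled homeomorphisms, as Sampaio does for tangent cones in \cite{S1}. The following lemma says that nearby cycles pass to such limits.

\begin{lem}\label{transport}
Let $\G$ and $\G'$ be families of complexes on $\C^{N'}$ over a field $k$, and let $s_j,s_j'$ be nonzero numbers tending to $0$. Let $g_j$ be embeddings into $\C^{N'}$, defined on open balls which exhaust $\C^{N'}$, and converging locally uniformly to a homeomorphism $g$ of $\C^{N'}$. Suppose that $g_j^{-1}\G'_{s_j'}\simeq\G_{s_j}$ on these balls. Then there is a field extension $\K$ of $k$ such that
\[
g^{-1}(\psi\G')\otimes\K\simeq\psi\G\otimes\K
\]
in the derived category of sheaves of $\K$-vector spaces.
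\end{lem}

\begin{proof}[Proof of Proposition \ref{redress}]
We identify sheaves on $\C^N$ with their direct images on $\C^{N'}$, which does not change their endomorphisms. Fix a limit $P=\psi\G^{a,b}$. Let $\G^0$ be the constant sheaf on $\{F(su,0)=0\}$ shifted by $[n]$, and put $P^0=\psi\G^0$. This is the Verdier specialization of $\C_{X_0}[n]$ at the origin, so it is isomorphic to its inverse image by any positive dilation \cite{V2}.

Fix a unit vector $e$ and choose $s_j$ with $s_j^a=t_j$. Since $h_j(B_\varepsilon)\supset B_{\varepsilon'}$, quasisymmetry gives
\[
\varepsilon'\le\eta(\varepsilon/\rho)\,|h_j(\rho e)|\quad\text{for }0<\rho<\varepsilon .
\]
Hence for large $j$ there is $\rho_j>0$ with $|h_j(\rho_je)|=|s_j|^b$, and $\rho_j\to0$. The maps
\[
g_j(u)=s_j^{-b}h_j(\rho_ju)
\]
are $\eta$-quasisymmetric and satisfy $g_j(0)=0$ and $|g_j(e)|=1$. A subsequence therefore converges locally uniformly to an $\eta$-quasisymmetric embedding $g$ of $\C^{N'}$ into itself \cite[Chapter 10]{H}. This embedding is proper and open, so it is a homeomorphism. We have $g_j^{-1}\G^{a,b}_{s_j}=\G^0_{\rho_j}$, and Lemma \ref{transport} gives
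\begin{equation}\label{iso1}
g^{-1}P\otimes\K\simeq P^0\otimes\K .
\end{equation}

Now put $\sigma_j=1/|g(je)|$ and $g_j'(u)=\sigma_jg(ju)$. Then $\sigma_j\to0$ and, as before, a subsequence of $(g_j')$ converges to a homeomorphism $g'$. By \eqref{iso1} and the invariance of $P^0$ under dilations, $g_j'^{-1}\mathcal P_{\sigma_j}\otimes\K\simeq P^0\otimes\K$. Apply Lemma \ref{transport} over $\K$ to the constant family with slice $P^0\otimes\K$ and to $\mathcal P\otimes\K$. For some extension $\K'$ of $\K$ we get
\begin{equation}\label{iso2}
g'^{-1}P^\infty\otimes\K'\simeq P^0\otimes\K' .
\end{equation}

The endomorphisms of an algebraically constructible complex form a finite dimensional space. Its dimension is not changed by a homeomorphism or by an extension of scalars. Thus \eqref{iso1} and \eqref{iso2} imply
\begin{equation}\label{dimensions}
\dim\End(P)=\dim\End(P^0)=\dim\End(P^\infty).
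\end{equation}

The functor $Q\mapsto Q^\infty$ is exact by (N2). If $u$ belongs to the support of $Q$, then (N3), applied to the zero covectors at the points $su$, shows that $0$ belongs to the support of $Q^\infty$. So this exact functor kills no nonzero object, and hence it is faithful. By \eqref{dimensions} the injection $\End(P)\to\End(P^\infty)$ is onto. In particular its image contains $\theta$.
\end{proof}

\section{Monodromy along the Hopf fibers}\label{hopf}

In this section we compute the action of $\alpha$ on a relative cohomology group. Fix a limit $P$, a generic form $\ell$, and linear coordinates $u=(y,v)\in\C\times\C^{N-1}$ with $y=\ell$.

A \emph{box} is a set $\Omega=D\times B$, where $D\subset\C$ is a closed disc centered at $0$ and $B\subset\C^{N-1}$ is a closed ball, with any center $v_0$, such that $0\notin\partial B$. We say that $\Omega$ is \emph{admissible} for a complex $Q$ if, at the points of $D\times\partial B$, the set $\ms(Q)$ contains no nonzero covector of the form
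\begin{equation}\label{covector}
c_1\,dy+c_2\,\overline{(v-v_0)}\cdot dv,\qquad c_1,c_2\in\C .
\end{equation}
For the constant sheaf on a complex manifold, this says that along $D\times\partial B$ the function $y$ is a submersion whose fibers are transverse to $\partial B$.

The \emph{critical values} of $Q$ are the numbers $\ell(u)$ with $(u,d\ell)\in\ms(Q)$. They are finite in number if $Q$ is algebraically constructible. If $\Omega$ is admissible, then $Ry_*(Q|_\Omega)$ is locally constant away from the critical values \cite[Section 5.4]{KS}. By (N3) and compactness, if $\G$ is a perverse family, a box admissible for $\psi\G$ is admissible for $\G_s$ when $s$ is small.

\begin{lem}\label{boxes}
There is $C\ge1$ such that, for all $R\ge1$ and $\rho\ge CR$, the box $\{|y|\le R,\ |v|\le\rho\}$ is admissible for $P$.
\end{lem}

\begin{proof}
Otherwise there are points $u_j=(y_j,v_j)$ with $|v_j|\ge j\max(1,|y_j|)$, and unit covectors $\xi_j\in\ms(P)$ at $u_j$ of the form \eqref{covector} with $v_0=0$. Put $s_j=1/|v_j|$, so that $(s_ju_j,\xi_j)\in\ms(\mathcal P_{s_j})$. By (N3), a subsequence converges to a point $(u,\xi)\in\ms(P^\infty)$ with
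\[
u=(0,v),\qquad |v|=1,\qquad \xi=c_1\,dy+c_2\,\bar v\cdot dv\ne0 .
\]
Since $P^\infty$ is locally constant along the punctured Hopf fibers, $\xi(u)=0$. Hence $c_2=0$, which contradicts \eqref{generic}.
\end{proof}

Take $R\ge1$ larger than the moduli of the critical values of $P$, and put
\[
D=\{|y|\le R\},\qquad B=\{|v|\le CR\},\qquad\Omega=D\times B .
\]
Fix $y_0\in\partial D$. For a closed topological disc $E\subset D$ containing $y_0$ define
\[
\Phi_E(Q)=H^0(E\times B,\{y_0\}\times B;Q).
\]
Moving $y_0$ once around $\partial D$ gives an automorphism $T$ of $\Phi_D(P)$.

\begin{lem}\label{action}
If $\alpha\in\End(P)$ satisfies $\alpha^\infty=\theta$, then $\alpha$ acts on $\Phi_D(P)$ as $T^{-1}$.
\end{lem}

\begin{proof}
Put $K=R\ell_*P$. By Lemma \ref{boxes} and the microlocal Morse lemma \cite[Section 5.4]{KS}, over the disc $|y|\le R'$, with $R'\ge R$, the complex $K$ can be computed from the restriction of $P$ to $\{|v|\le CR'\}$. In particular $K$ is locally constant on $\{|y|\ge R\}$, and for $0<|s|\le1$ we have
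\[
\Phi_D(\mathcal P_s)=H^0(s^{-1}D,\{y_0/s\};K).
\]
These groups, and their analogues in other degrees, form local systems in $s$. The fiber at $s=1$ is $\Phi_D(P)$. On the circle $|s|=1$ the disc $s^{-1}D$ is fixed and $y_0/s$ goes around it backwards, so the monodromy is $T^{-1}$. By (N1) we obtain an isomorphism $\Phi_D(P^\infty)\simeq\Phi_D(P)$ which carries the action of $\theta$ to $T^{-1}$. It is natural in $P$, so it also carries the action of $\alpha^\infty$ to that of $\alpha$.
\end{proof}

\section{Proof of Proposition \ref{nocritical}}\label{proofnocritical}

We first recall some Picard--Lefschetz theory from \cite{L}. Add parameters to $F$ to get a deformation $X_\lambda$, $\lambda=(t,w)$, such that the sets $X_\lambda\cap\{\ell=y\}$ form a versal deformation of $X_0\cap H$ with parameters $(y,\lambda)$. Take $0<\varepsilon_1\ll\varepsilon_2\ll1$ and, for small $\lambda$, let $Z_\lambda$ be the part of $X_\lambda$ in $\{|y|\le\varepsilon_1,\ |v|\le\varepsilon_2\}$. A regular fiber $M$ of $\ell|_{Z_\lambda}$ is a Milnor fiber of $X_0\cap H$.

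For general $\lambda$ the set $Z_\lambda$ is a Milnor fiber of $X_0$, and $\ell|_{Z_\lambda}$ is a Morse function with distinct critical values. By the L\^e--Greuel formula their number is
\begin{equation}\label{legreuel}
r=\mu(X_0)+\mu(X_0\cap H).
\end{equation}
A distinguished system of paths gives vanishing cycles $\delta_1,\ldots,\delta_r\in\widetilde H_{n-1}(M)$. The following is a form of the connectedness theorem of Gabrielov \cite{Ga} and Lazzeri \cite{Laz}.

\begin{lem}\label{connected}
Suppose that $1\le q<r$ and that $\delta_i\cdot\delta_j=0$ whenever $i\le q<j$. Then $\mu(X_0\cap H)\le1$.
\end{lem}

\subsection{Choice of the scale}
The sum of the Milnor numbers of the singular points of $X_t$ near $0$ is at most $\mu(X_0)$. So the origin is the only singular point of $X_t$. Let $\mathcal C\subset\mathcal X$ be the set where $d_z(F,\ell)$ is not onto. It meets $\{t=0\}$ only at the origin. Hence it is a curve, finite over the $t$-axis, and it contains this axis.

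Suppose that $\mathcal C$ has other branches. For a suitable $a$, the critical points of $\ell$ on $X_{s^a}\setminus\{0\}$ are given by finitely many holomorphic arcs $z_i(s)$ with $z_i(0)=0$. Let $b$ be the least of their orders, and put
\[
u_i=\lim_{s\to0}s^{-b}z_i(s),\qquad \G=\G^{a,b},\qquad P=\psi\G .
\]
We may assume $u_1\ne0$. By (N3) we have $(u_i,d\ell)\in\ms(P)$ for every $i$. Thus the numbers $\ell(u_i)$ are critical values of $P$, and $c=\ell(u_1)$ is nonzero by \eqref{generic}.

Take $\Omega=D\times B$ as in Section \ref{hopf}, large enough to contain all the $u_i$ in its interior. Choose closed semialgebraic topological discs $D_1,D_2\subset D$, which meet each other and $\partial D$ only at $y_0$, such that:
\begin{enumerate}
\item $c$ is in the interior of $D_1$;
\item $0$ and all critical values of $P$ other than $c$ are in the interior of $D_2$;
\item in the complement of these values, $\partial D$ is homotopic to the loop $\partial D_1$ followed by the loop $\partial D_2$.
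\end{enumerate}

Fix a small $s\ne0$ and put $t=s^a$. For $E\subset D$, let $Z(E)$ be the part of $Z_{(t,0)}$ where $\ell\in s^bE$, and let $M=Z(\{y_0\})$. All critical values of $\ell$ on $Z_{(t,0)}$ lie in the interiors of $s^bD_1$ and $s^bD_2$. Therefore
\begin{equation}\label{splitting}
H_n(Z(D),M)=H_n(Z(D_1),M)\oplus H_n(Z(D_2),M).
\end{equation}
Let $T_*$ be the automorphism of $H_n(Z(D),M)$ obtained by moving $y_0$ around $\partial D$.

\subsection{Splitting of the vanishing cycles}\mbox{}

\medskip
\noindent\emph{Assertion 1. The automorphism $T_*$ preserves both summands of \eqref{splitting}.}
\medskip

Restriction gives an isomorphism $\Phi_D(P)\simeq\Phi_{D_1}(P)\oplus\Phi_{D_2}(P)$, and every endomorphism of $P$ preserves the two summands. Since $P$ is redressable, Lemma \ref{action} shows that $T$ preserves them.

Let $Y_s(E)=s^{-b}X_{s^a}\cap(E\times B)$. The box $\Omega$ is admissible for $\G_s$, and no critical value of $\ell$ on $Y_s(D)$ meets $\partial D$, $\partial D_1$ or $\partial D_2$. Moreover, Whitney's conditions hold along $\{u=0\}$ for small $s\ne0$. By Thom's isotopy lemma, for $E=D,D_1,D_2$ the pairs $(Y_s(E),Y_s(\{y_0\}))$ are locally trivial over a punctured $s$-disc. For $E=D$ we may also let $y_0$ vary in $\partial D$. So (N1) gives isomorphisms
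\[
\Phi_E(P)\simeq H^n(Y_s(E),Y_s(\{y_0\})),
\]
compatible with restrictions and with the motion of $y_0$.

By the choice of $b$ and $\Omega$, the function $\ell$ has no critical point on $Z(D)$ outside $s^b\Omega$. Hence the closure of $Z(D)\setminus s^b\Omega$ is a trivial bundle of manifolds with boundary over $s^bD$. By excision, the last group is $H^n(Z(E),M)$, with the same compatibilities. The assertion follows by passing to dual spaces.

\medskip
Now take a general $\lambda$ very close to $(t,0)$. Choose a distinguished system of paths from $s^by_0$ whose first $q$ members lie in $s^bD_1$ and whose other members lie in $s^bD_2$. We have $q\ge1$ because of the critical point $z_1(s)$. The singular point of $X_t$ alone produces $\mu(X_t)+\mu(X_t\cap H)$ critical values in $s^bD_2$, so
\begin{equation}\label{count}
r-q\ge\mu(X_t)+\mu(X_t\cap H)>0 .
\end{equation}

\medskip
\noindent\emph{Assertion 2. We have $\delta_i\cdot\delta_j=0$ whenever $i\le q<j$.}
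\medskip

For $x\in\widetilde H_{n-1}(M)$ and $k=1,2$, let $\tau_k(x)\in H_n(Z(D_k),M)$ be the class swept out by $x$ when it is transported along $\partial D_k$. Let $m_1$ be the monodromy of $M$ along $\partial D_1$. When the base point goes around $\partial D$, a relative cycle changes by the chain swept out by its boundary. Thus (see \cite[Section 6]{Lam})
\begin{equation}\label{sweep}
T_*\Delta-\Delta=\pm\bigl(\tau_1(\partial\Delta)+\tau_2(m_1\partial\Delta)\bigr),\qquad\Delta\in H_n(Z(D),M).
\end{equation}

Fix $j>q$. The cycle $\delta_j$ bounds in the part of $Z_\lambda$ over $s^bD_2$. This part lies in a neighborhood which retracts onto $Z(D_2)$, so $\delta_j=\partial\Delta$ for some $\Delta\in H_n(Z(D_2),M)$. Assertion 1 and \eqref{sweep} give $\tau_1(\delta_j)=0$.

The set $Z(D_1)$ contains no singular point of $X_t$, so its topology is not changed by the perturbation. Hence the thimbles $\Delta_1,\ldots,\Delta_q$ of $\delta_1,\ldots,\delta_q$ form a basis of $H_n(Z(D_1),M)$. The Picard--Lefschetz formula reads
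\[
\tau_1(x)=\sum_{i=1}^q\pm(x_i\cdot\delta_i)\Delta_i,\qquad x_1=x,\qquad x_{i+1}=x_i\pm(x_i\cdot\delta_i)\delta_i .
\]
For $x=\delta_j$ all the coefficients vanish. Then $x_i=\delta_j$ and $\delta_j\cdot\delta_i=0$ for every $i\le q$, as asserted.

\subsection{End of the proof}
By Assertion 2 and Lemma \ref{connected} we have $\mu(X_0\cap H)\le1$. Since $X_t$ is singular at the origin, $\mu(X_t\cap H)\ge1$. Together with $\mu(X_t)=\mu(X_0)$, the relations \eqref{legreuel} and \eqref{count} now give $r-q\ge r$, contrary to $q\ge1$.

Therefore $\mathcal C$ is the $t$-axis. It follows that all $r$ Morse points come from the origin of $X_t$, that is, $r=\mu(X_t)+\mu(X_t\cap H)$. Comparing with \eqref{legreuel} we obtain $\mu(X_t\cap H)=\mu(X_0\cap H)$.\qed

\section{Proof of Proposition \ref{heredity}}\label{sections}

Nearby cycles do not in general commute with restriction to a hyperplane through the origin. We show that they do in the absence of critical points.

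\begin{lem}\label{basechange}
Let $\G$ be a perverse family with the following properties:
\begin{enumerate}
\item $H\setminus\{0\}$ is transverse to a Whitney stratification adapted to $\psi\G$;
\item if $\Omega=D\times B$ is admissible for $\psi\G$, then $Ry_*(\G_s|_\Omega)$ is locally constant on $D\setminus\{0\}$ for all small $s\ne0$.
\end{enumerate}
Then the natural morphism $(\psi\G)|_H\to\psi(\G|_{H\times\C})$ is an isomorphism.
\end{lem}

\begin{proof}
Fix $(0,v_0)\in H$. A small sphere $\partial B$ centered at $v_0$ avoids the origin and is transverse in $H$ to the traces of the strata. By (1), no nonzero covector \eqref{covector} belongs to $\ms(\psi\G)$ over $\{0\}\times\partial B$. Hence $\Omega=D\times B$ is admissible when $D$ is small. Such boxes form a basis of neighborhoods of $(0,v_0)$.

By (2), the restriction $R\Gamma(\Omega,\G_s)\to R\Gamma(\{0\}\times B,\G_s)$ is an isomorphism for all small $s\ne0$. By (N1), the morphism
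\[
R\Gamma(\Omega,\psi\G)\to R\Gamma(\{0\}\times B,\psi(\G|_{H\times\C}))
\]
is an isomorphism too. Letting $\Omega$ shrink to $(0,v_0)$ we get an isomorphism of stalks.
\end{proof}

\begin{proof}[Proof of Proposition \ref{heredity}]
Fix $a,b$ and put $\G=\G^{a,b}$ and $P=\psi\G$. Both families $\G$ and $\mathcal P$ satisfy (1), because $\ell$ is generic.

Let $\Omega=D\times B$ be admissible for $P$, and let $S$ be a small punctured $s$-disc. By Proposition \ref{nocritical} and Ehresmann's theorem, the map $(y,s)$ makes the part of the support of $\G$ in $\Omega\times S$ a fiber bundle over $(D\setminus\{0\})\times S$. So $\G$ satisfies (2). By (N1) it also follows that $Ry_*(P|_\Omega)$ is locally constant on $D\setminus\{0\}$.

Next let $\Omega$ be admissible for $P^\infty$. For small $s$ it is admissible for $\mathcal P_s$, which means that $s^{-1}\Omega$ is admissible for $P$. By the previous paragraph, $\mathcal P$ satisfies (2).

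We apply Lemma \ref{basechange} to both families. For $\G$ it shows that the limit of $X_t\cap H$ with exponents $a,b$ is $P_H=P|_H[-1]$. For $\mathcal P$ it gives an isomorphism
\[
P^\infty|_H[-1]\simeq(P_H)^\infty ,
\]
which commutes with the monodromies and with the action of $\End(P)$. Hence, if $\alpha^\infty$ is the Hopf monodromy of $P^\infty$, then $\alpha|_H[-1]$ induces the Hopf monodromy of $(P_H)^\infty$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

\begin{prop}\label{induction}
In a redressable family of ICIS with constant Milnor number, $\mu^*(X_t)$ is constant for small $t$.
\end{prop}

\begin{proof}
We may assume that $X_0$ is singular. Take any sequence $t_j\to0$. Consider flags of linear subspaces $\C^N=H_0\supset H_1\supset\cdots\supset H_n$, with $H_k$ of codimension $k$. For each of the germs $X_0$ and $X_{t_j}$, the flags which compute $\mu^*$ contain a dense Zariski open set.

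We choose $H_1,\ldots,H_n$ successively, so that the flag lies in all these open sets and $H_{k+1}$ is generic in $H_k$ for the family $X_t\cap H_k$. At each step only countably many proper algebraic subsets must be avoided. By Propositions \ref{nocritical} and \ref{heredity} and induction on $k$, the family $X_t\cap H_k$ has constant Milnor number for $k\le n$ and is redressable for $k<n$. Thus $\mu^*(X_{t_j})=\mu^*(X_0)$ for large $j$. Since the sequence was arbitrary, the proposition follows.
\end{proof}

Let $h_t$ be a bilipschitz trivialization. In view of Proposition \ref{induction} and Theorem \ref{criterion}, two steps remain.

\medskip
\noindent\textbf{Step 1.} \emph{The Milnor number is constant.} A complex analytic germ which is bilipschitz homeomorphic to a smooth germ is smooth \cite{S1}. Hence, in a fixed neighborhood, $X_t$ has no singular point other than the origin. For a fixed small $\varepsilon$ and all small $t$ we have
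\[
X_t\cap B_{\varepsilon/L}\subset h_t(X_0\cap B_\varepsilon)\subset X_t\cap B_{L\varepsilon}.
\]
The spheres with radii between $\varepsilon/L$ and $L\varepsilon$ are transverse to $X_t$, so the composite inclusion is a homotopy equivalence. The middle set is contractible. Therefore
\[
1=\chi(X_t\cap B_{L\varepsilon})=1+(-1)^n\bigl(\mu(X_0)-\mu(X_t)\bigr).
\]

\medskip
\noindent\textbf{Step 2.} \emph{The family is redressable.} We make the trivialization ambient by doubling the dimension, as in \cite{S1}. By Kirszbraun's theorem, $h_t|_{X_0\cap B_\varepsilon}$ and its inverse extend to $L$-Lipschitz maps $f_t,g_t:\C^N\to\C^N$. Let $\widehat h_t$ be the map of $\C^N\times\C^N$ obtained by applying successively
\[
(z,w)\mapsto(z,w+f_t(z)),\qquad(z,w)\mapsto(z-g_t(w),w),\qquad(z,w)\mapsto(w,z).
\]
It is a homeomorphism which fixes the origin and is bilipschitz with constant $(1+L)^2$. For $z\in X_0\cap B_\varepsilon$ it sends $(z,0)$ to $(h_t(z),0)$. Since $h_t(X_0\cap B_\varepsilon)$ contains $X_t\cap B_{\varepsilon/L}$, the sets $\widehat h_t^{-1}(X_t\times\{0\})$ and $X_0\times\{0\}$ agree in a ball independent of $t$. Proposition \ref{redress} now applies with $N'=2N$.\qed

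\section{Proof of Lemmas \ref{transport} and \ref{connected}}\label{lemmas}

\subsection{Proof of Lemma \ref{transport}}
Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$ and let $\K=\prod_\omega k$ be the ultrapower of $k$. Recall that ultraproducts of vector spaces are exact, and that $\prod_\omega V=V\otimes_k\K$ when $V$ is finite dimensional.

Choose injective resolutions $I_j$ of the $\G_{s_j}$, with a common lower bound on the degrees. Let $\mathcal I$ be the complex of sheaves of $\K$-vector spaces associated with the complex of presheaves
\[
U\mapsto\prod\nolimits_\omega\Gamma(U,I_j),\qquad U\text{ open and bounded}.
\]
Other resolutions are homotopy equivalent to the $I_j$ and give a homotopy equivalent complex. Define $I_j'$ and $\mathcal I'$ from $\G'$ in the same way.

\medskip
\noindent\emph{Assertion. We have $\psi\G\otimes\K\simeq\mathcal I$, and likewise $\psi\G'\otimes\K\simeq\mathcal I'$.}
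\medskip

Let $\widetilde S_\delta$ be the universal covering of $\{0<|s|<\delta\}$, and choose lifts of the points $s_j$. Let $J$ be an injective resolution of the inverse image of $\G$ on the covering. By definition, $\psi\G$ is represented by the sheafification of
\[
U\mapsto\varinjlim_\delta\Gamma(U\times\widetilde S_\delta,J).
\]
The restriction of $J$ to the slice at the lift of $s_j$ has a quasi-isomorphism to $I_j$. These maps define a morphism $\psi\G\otimes\K\to\mathcal I$. Let $U$ be a small enough ball centered at a point $u$. By the Milnor--L\^e fibration theorem, for small $\delta$ and large $j$ the restriction
\[
H^*(U\times\widetilde S_\delta,J)\to H^*(U,\G_{s_j})
\]
is an isomorphism, and both sides equal the finite dimensional space $H^*(\psi\G)_u$. Taking the ultraproduct and shrinking $U$, we see that our morphism is a quasi-isomorphism at $u$. This proves the assertion.

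\medskip
By hypothesis we can take $I_j=g_j^{-1}I_j'$ on the domain of $g_j$. Then $\Gamma(U,I_j)=\Gamma(g_j(U),I_j')$. Let $U,U'$ be bounded open sets with $\overline U\subset U'$. For large $j$ we have
\[
g_j(U)\subset g(U')\qquad\text{and}\qquad g(U)\subset g_j(U').
\]
The first inclusion follows from uniform convergence, and the second from the stability of the topological degree. We obtain restriction maps
\[
\prod\nolimits_\omega\Gamma(g(U'),I_j')\to\prod\nolimits_\omega\Gamma(U,I_j),\qquad
\prod\nolimits_\omega\Gamma(U',I_j)\to\prod\nolimits_\omega\Gamma(g(U),I_j').
\]
They are compatible with shrinking $U$ and $U'$, and their composites are ordinary restrictions. After sheafification they give mutually inverse morphisms between $g^{-1}\mathcal I'$ and $\mathcal I$. The lemma follows from the assertion.\qed

\subsection{Proof of Lemma \ref{connected}}
The discriminant $\Sigma$ of the versal deformation of $X_0\cap H$ is an irreducible hypersurface. Consequently, up to sign, all vanishing cycles lie in a single orbit of the monodromy group $\Gamma$ \cite[Chapter 7]{L}. The $y$-axis meets $\Sigma$ only at the origin, so $\Sigma$ is given by a Weierstrass polynomial in $y$. By the Zariski--van Kampen theorem, the fundamental group of the complement of $\Sigma$ is generated by loops in the $y$-disc over a general $\lambda$. Hence $\Gamma$ is generated by the transformations
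\[
x\mapsto x\pm(x\cdot\delta_i)\delta_i,\qquad i=1,\ldots,r .
\]
The Milnor fiber $Z_\lambda$ is $(n-1)$-connected and is obtained from $M$ by attaching $n$-cells along the $\delta_i$. So the $\delta_i$ span $\widetilde H_{n-1}(M)$.

By hypothesis, the span of $\delta_1,\ldots,\delta_q$ is invariant under all the generators of $\Gamma$. It therefore contains every vanishing cycle and equals $\widetilde H_{n-1}(M)$. Then $\delta_r$ is orthogonal to all the $\delta_i$, so it is fixed by $\Gamma$. It follows that $\delta_i=\pm\delta_r$ for every $i$, and $\dim\widetilde H_{n-1}(M)\le1$.\qed

\section{Quasiconformal triviality}\label{qc}

\begin{proof}[Proof of Theorem \ref{second}]
Suppose that the maps $h_t$ are $K$-quasiconformal on $B_{3\varepsilon}$. Then they are $\eta$-quasisymmetric on $B_\varepsilon$, with $\eta$ depending only on $K$ and $N$ \cite[Theorem 11.14]{H}. Since $(z,t)\mapsto(h_t(z),t)$ is a germ of homeomorphism, the sets $h_t(B_\varepsilon)$ contain a fixed ball for small $t$. By Proposition \ref{redress} with $N'=N$, the family is redressable.

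For hypersurfaces the Milnor number is an invariant of the embedded topological type \cite{T}, so it is constant. In the other case it is constant by hypothesis. We conclude by Proposition \ref{induction} and Theorem \ref{criterion}.
\end{proof}

\end{document}
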